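\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lim}{\mathbb{L}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\green}{\mathrm{green}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}

\title{Exceptional times for percolation under diffusive dynamics\\ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
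\maketitle

\begin{abstract}
We study critical bond percolation on $\Z^d$, $d\geq 2$, and on any quasi-transitive graph with $p_c<1$, when the configuration is driven by diffusions. We prove that an infinite cluster appears at a set of \textbf{exceptional times} of positive Hausdorff dimension. This holds for independent Brownian labels and, on $\Z^d$, for two local \textbf{conservative} dynamics: the Gaussian counterpart of the nearest-neighbour exclusion process, and a system of Brownian particles. It covers dimension three. It also covers high dimensions, where Poisson clocks and exclusion processes produce no exceptional time.

The proof rests on a static estimate: on every such graph, the Fourier weight of the incipient infinite cluster up to level $k$ is $O(k^{2-\eps})$. The Schramm--Steif inequality gives $O(k^2)$, which just fails for diffusions. We use neither planarity nor any critical exponent. The case of Poisson clocks or exclusion in dimensions $3\le d\le 10$ is not settled here.
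\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Dynamical percolation}

Let $\G=(V,E)$ be an infinite, connected, locally finite graph. We assume that $\G$ is \textbf{quasi-transitive}, that is, its automorphism group has finitely many orbits on $V$, and that its critical parameter for bond percolation satisfies $p_c<1$. Throughout the paper $p=p_c$, and $\Pro$ is the product measure of parameter $p$ on $\Omega=\{0,1\}^E$. Edges in state $1$ are open. Under $\Pro$ there is no infinite cluster. This is classical on $\Z^2$, was proved on $\Z^d$ for $d\geq 11$ by the lace expansion (see \cite{FH}), and was recently obtained for all the graphs above in \cite{OAI}.

Suppose now that $(\omega_t)_{t\geq 0}$ is a stationary process with $\omega_t\sim\Pro$. A time $t$ is \textbf{exceptional} if $\omega_t$ contains an infinite cluster. In the model of H\"aggstr\"om, Peres and Steif \cite{HPS}, the edges are resampled by independent Poisson clocks. They showed that there is no exceptional time in high dimensions. Schramm and Steif \cite{SS} proved that exceptional times exist for site percolation on the triangular lattice. Garban, Pete and Schramm \cite{GPS} computed their dimension and proved existence on $\Z^2$. Tassion and Vanneuville \cite{TV} later found an approach without Fourier analysis. See \cite{Steif} for a survey.

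Garban and Vanneuville \cite{GV}, building on \cite{BGS}, asked what happens when the dynamics is \textbf{conservative}. They treated symmetric exclusion processes. They found no exceptional time for $d\geq 11$, whatever the kernel, and found exceptional times in the plane when the jumps have a heavy enough tail.

All these existence proofs on lattices rely on planar tools: box-crossing estimates, quasi-multiplicativity and bounds on arm exponents. We do not know of a result in the literature that produces exceptional times on $\Z^3$, for any dynamics preserving $\Pro$.

\subsection{Percolation under diffusive dynamics}

We consider dynamics in which the state of an edge is read off a diffusion. Brownian motion is a classical alternative to Poisson updating: see \cite{BMW} for continuum percolation, and \cite{JS} for circle covering, where the two are compared.

\begin{defi}[The dynamics considered in this work]\label{d.ex} $ $
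\begin{enumerate}
\item \textbf{Brownian labels} (any $\G$). Each edge carries an independent stationary reflected Brownian motion on $[0,1]$. It is open when its label is at most $p$.

\item \textbf{Gaussian exchange dynamics} ($\G=\Z^d$). Let $K$ be a symmetric, translation invariant transition matrix on $E$. Assume that $E$ can be split into pairs $\{e,e'\}$ on which $K(e,e')\geq\kappa_0>0$. The nearest-neighbour kernel and the power-law kernels of \cite{GV} are examples. Start from independent standard Gaussian variables and solve
\[
d\xi_t(e)=\sum_{e'}K(e,e')\big(\xi_t(e')-\xi_t(e)\big)\,dt+\sum_{e'}\sqrt{2K(e,e')}\,dB_t(e,e')\,,
\]
where the $B(e,e')=-B(e',e)$ are otherwise independent Brownian motions. Whatever $e$ gains is lost by another edge. The solution is the stationary Gaussian field with covariance $e^{-|t|(I-K)}$, which is also the space-time correlation of the $K$-exclusion process. The edge $e$ is open when $\xi_t(e)\geq h$, where $h$ is chosen so that this has probability $p$.

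\item \textbf{Brownian particles} ($\G=\Z^d$). The points of a Poisson process in $\R^d$ move as independent Brownian motions. An edge is open when the closed ball of radius $1/8$ around its midpoint contains a particle. The intensity is chosen so that this has probability $p$.
\end{enumerate}
\end{defi}

We need only one property of these processes. For finite $S\subseteq E$, let
\[
\chi_S(\omega)=\prod_{e\in S}\frac{\omega_e-p}{\sqrt{p(1-p)}}\,,\qquad \widehat f(S)=\E[f\chi_S]\,.
\]
The $\chi_S$ form an orthonormal basis of $L^2(\Pro)$. A function is \textbf{local} if it depends on finitely many edges.

\begin{defi}\label{d.rough}
A \textbf{dynamics} is a stationary measurable process $(\omega_t)_{t\geq0}$ with $\omega_t\sim\Pro$, such that each edge is open during a closed set of times. It is \textbf{$\gamma$-rough} if there is $C<\infty$ such that, for all local $f$ and all $t\in(0,1]$,
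\begin{equation}\label{e.rough}
\E\big[f(\omega_0)f(\omega_t)\big]\leq C\sum_S\frac{\widehat f(S)^2}{1+t\,|S|^{1/\gamma}}\,.
\end{equation}
\end{defi}

For instance, \eqref{e.rough} holds if the edges evolve independently and the correlation of $\omega_0(e)$ and $\omega_t(e)$ lies in $[0,1-ct^\gamma]$. Poisson clocks correspond to $\gamma=1$.

\subsection{Main results}

\begin{prop}\label{p.ex}
The dynamics of Definition~\ref{d.ex} are $\frac12$-rough.
\end{prop}

\begin{thm}\label{t.main}
There is $\eps>0$, depending only on $p_c(\G)$, such that the following holds for every $\gamma$-rough dynamics with $\gamma<1/(2-\eps)$. For each $0<b<1-(2-\eps)\gamma$, with positive probability the exceptional times in $[0,1]$ form a set of Hausdorff dimension at least $b$. If the dynamics is ergodic under a group of automorphisms of $\G$, this holds almost surely.

In particular, on $\Z^d$ for every $d\geq2$, each dynamics of Definition~\ref{d.ex} has almost surely a set of exceptional times of dimension at least $\eps/2$. For Brownian labels this is true on every quasi-transitive graph with $p_c<1$.
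\end{thm}

For $d\geq11$, the exclusion process with a given kernel thus has no exceptional time \cite{GV}, while the Gaussian process with the same space-time correlation has some. The method also gives a statement about Poisson clocks, provided that two time parameters are allowed.

\begin{prop}\label{p.two}
Let $(\eta_t)$ and $(\eta'_t)$ be independent copies of the dynamical percolation of \cite{HPS} on $\G$, with parameter $\sqrt{p_c}$. Almost surely there are $t,t'\in[0,1]$ such that the edges open in both $\eta_t$ and $\eta'_{t'}$ contain an infinite cluster.
\end{prop}

Both results follow from Theorem~\ref{t.spec} below, a bound on the low frequencies of the incipient infinite cluster. The $\eps$ that we obtain is small. To treat one-parameter Poisson or exclusion dynamics in dimension three, one would need an exponent below $1$ in place of $2-\eps$, and our argument does not give this.

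\paragraph{Organization of the paper.} Section~\ref{s.back} states the spectral estimate and describes its proof. Proposition~\ref{p.ex} is proved in Section~\ref{s.ex}. In Section~\ref{s.times} we deduce Theorem~\ref{t.main} and Proposition~\ref{p.two} from the spectral estimate. The estimate itself is proved in Section~\ref{s.spec}, which is the core of the paper.

\section{Background and outline of proof}\label{s.back}

\subsection{Green vertices and the incipient infinite cluster}\label{ss.iic}

We use the ghost field of Aizenman and Barsky \cite{AB}. Colour each vertex \textbf{green} with probability $q$, independently of everything else, and write $\Pro_q$ for the joint law of $\omega$ and the colours. Let $\{x\leftrightarrow\green\}$ be the event that the cluster $C_x$ of $x$ contains a green vertex. Set
\[
M(q)=\max_{x\in V}\Pro_q[x\leftrightarrow\green]\,.
\]
By quasi-transitivity, there are a vertex $o$ and a sequence $q_n\to0$ along which the maximum is attained at $o$.

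We use one classical fact about critical percolation on quasi-transitive graphs, namely $\E|C_o|=\infty$ \cite{AN,AV}. By Fatou's lemma it gives $q/M(q)\to0$.

Fix a non-principal ultrafilter on the integers and define, along it,
\[
\Lim[Y]=\lim_n\frac{\E_{q_n}[Y]}{M(q_n)}\,.
\]
We apply this only to bounded variables $Y$, or to events, that vanish unless one of finitely many given vertices is connected to a green vertex. On these, $\Lim$ is finite, linear and positive. Moreover, for every $x\in V$,
\begin{equation}\label{e.L}
\Lim[x\leftrightarrow\green]\leq1\,,\qquad \Lim[o\leftrightarrow\green]=1\,,\qquad \Lim[x\text{ is green}]=0\,.
\end{equation}
There is therefore a probability measure $\nu$ on $\Omega$ such that
\[
\nu(f)=\Lim\big[f\,\un_{o\leftrightarrow\green}\big]\qquad\text{for all local }f\,.
\]
It is a version of Kesten's \textbf{incipient infinite cluster} \cite{Kesten}; we do not need it to be unique. By \eqref{e.L}, $\nu(C_o=W)=0$ for every finite set $W$. Hence $C_o$ is $\nu$-almost surely infinite.

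\subsection{The spectral estimate}

Let $\widehat\nu(S)=\nu(\chi_S)$. Let $E_n$ be the set of edges with an endpoint at distance less than $n$ from $o$. The density of $\nu$ with respect to $\Pro$ on the edges of $E_n$ is
\[
\varphi_n=\sum_{S\subseteq E_n}\widehat\nu(S)\chi_S\,.
\]

\begin{thm}\label{t.spec}
There are $\eps>0$ and $C<\infty$, depending only on $p$, such that for all $k\geq1$,
\[
\sum_{|S|\leq k}\widehat\nu(S)^2\leq C\,k^{2-\eps}\,.
\]
\end{thm}

Our proofs use that all clusters are finite under $\Pro$, which is the result of \cite{OAI}. The existence of times with an infinite cluster does not depend on that result, since it would be obvious if $\Pro$ had infinite clusters.

\subsection{Outline of proof}

Explore the cluster of $o$ edge by edge, and let $Z$ be the density of $\nu$ on the edges revealed so far. We call $Z$ the \textbf{capacity}. It is a nonnegative martingale with increments at most $1$, so it reaches a level $z$ with probability about $1/z$. The proof has two parts.

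\paragraph{A. Far from the origin.} Whether the explored set is connected to a green vertex can be decided by exploring the clusters of the green vertices. This reveals any given edge with probability at most $2M(q)$. We apply the Schramm--Steif inequality \cite{SS} to this algorithm. It shows that once $Z\geq k^2$, a function of degree $k$ hardly feels the rest of the conditioning. Alone, this gives the bound $Ck^2$. For $\gamma=1/2$ the second moment would then be bounded only by $\int_0^1dt/t$.

\paragraph{B. Near the origin.} While $Z$ grows from $k^{3/2}$ to $k^2$, we set aside a few edges without looking at them. At each scale there is a positive chance that one of them is then seen to separate $o$ from infinity. We call such an edge a \textbf{switch}. A given edge is a switch with probability much smaller than $1/k$, so a function of degree $k$ barely depends on the switches. A connection to infinity, however, needs all of them to be open. With order $\log k$ switches we gain a power of $k$.

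The difficulty is that many of the edges set aside could lead to the same large cluster, so that none of them is pivotal. In the plane one would rule this out with box-crossing estimates. We use instead the martingale inequality \eqref{e.key}.

\medskip

Several ingredients have antecedents. Exploring from a ghost field to get a uniform revealment is taken from Hutchcroft \cite{Hut}. That a long connection has at least as many pivotal edges as the inverse of its probability goes back to Menshikov \cite{Men}. Bounding the conditional influence of an explored edge by $M(q)$ is central in Vanneuville's proof of sharpness \cite{Van}.

\section{Warm-up without percolation: proof of Proposition~\ref{p.ex}}\label{s.ex}

In each example, $\omega_t$ is a function of a reversible Markov process with semigroup $e^{-t\cL}$. We first find a second reversible semigroup $e^{-t\cL_0}$, with the same invariant law, such that:
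\begin{enumerate}
\item[(a)] $\cL_0\leq\cL$ in the sense of quadratic forms;
\item[(b)] under $\cL_0$, the edges split into blocks of size one or two that evolve independently;
\item[(c)] there are $c,t_0>0$ such that, for $t\leq t_0$ and any two configurations $\sigma,\sigma'$ of a block that differ at one edge, the block is in state $\sigma$ at time $0$ and in state $\sigma'$ at time $t$ with probability at least $c\sqrt t$.
\end{enumerate}

For Brownian labels, take $\cL_0=\cL$.

In the other two examples, $e^{-t\cL}$ acts on the $n$-th Wiener--It\^o chaos as $(e^{-t\Lambda})^{\otimes n}$, where $\Lambda$ is a one-particle operator (see \cite{Janson,LP}). To get (a) it is thus enough to choose $\Lambda_0\leq\Lambda$.

For the Gaussian dynamics, $\Lambda=I-K$. We let $\Lambda_0$ have the form $\kappa_0\sum(u_e-u_{e'})^2$, summed over the given pairs. In each pair the sum of the two spins is then frozen, and their difference is an Ornstein--Uhlenbeck process.

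For Brownian particles, $\Lambda$ has the form $\frac12\int_{\R^d}|\nabla u|^2$. We let $\Lambda_0$ have the form $\frac12\sum_e\int_{B_e}|\nabla u|^2$, where the $B_e$ are the disjoint balls of radius $1/4$ around the midpoints. Particles are then reflected inside these balls and frozen outside.

In all three cases (b) is clear. For (c), ask that the relevant label, spin or particle start within $\sqrt t$ of its threshold and cross it. In the second example, also ask that the other spin stay away from $h$ on the prescribed side. In the third, also ask that $B_e$ contain a single particle.

If $f$ depends on one block and $v\leq t_0$, then (c) gives
\[
\langle f,(1-e^{-v\cL_0})f\rangle=\tfrac12\,\E\big[(f(\omega_v)-f(\omega_0))^2\big]\geq c'\sqrt v\sum_S|S|\widehat f(S)^2\,.
\]
So the compression of $e^{-v\cL_0}$ to such functions is a positive operator, bounded above by the multiplier $e^{-c'\sqrt v|S|}$. Inequalities between positive operators are preserved by tensor products, and $e^{-v\cL_0}$ decreases with $v$. Hence, for every local $f$ and every $v\geq0$,
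\[
\langle f,e^{-v\cL_0}f\rangle\leq\sum_S\widehat f(S)^2\exp\big(-c'\sqrt{v\wedge t_0}\,|S|\big)\,.
\]
By (a) and the monotonicity of the resolvent,
\[
e^{-t\cL}\leq(1+t\cL)^{-1}\leq(1+t\cL_0)^{-1}=\int_0^\infty e^{-u}e^{-tu\cL_0}\,du\,.
\]
Finally, $\int_0^\infty e^{-u}\exp(-c'\sqrt{tu\wedge t_0}\,n)\,du\leq C/(1+tn^2)$ for $t\leq1$ and $n\geq0$. This is \eqref{e.rough} with $\gamma=1/2$.

The sets of open times are closed because the underlying paths are continuous and, in the third example, only finitely many particles visit a given ball in bounded time. \qed

\section{Exceptional times at criticality: proofs of Theorem~\ref{t.main} and Proposition~\ref{p.two}}\label{s.times}

In this section we assume Theorem~\ref{t.spec}. Summing over dyadic ranges of $|S|$, it gives
\begin{equation}\label{e.sum}
\sum_S\widehat\nu(S)^2(1+|S|)^{-r}<\infty\qquad\text{for every }r>2-\eps\,.
\end{equation}
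We follow the second moment method of \cite{SS}, applied to the density $\varphi_n$ as in \cite{HPS15}.

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $\mathcal T_n$ be the set of $t\in[0,1]$ at which $o$ is connected to distance $n$. These sets are closed and decrease with $n$, and every time in their intersection is exceptional. Since $C_o$ is infinite under $\nu$, the random measure
\[
\mu_n(dt)=\varphi_n(\omega_t)\,\un_{[0,1]}(t)\,dt
\]
is supported on $\mathcal T_n$. Its mean mass is $1$.

For $0<b<1$ and $\lambda\geq0$ we have $\int_0^1t^{-b}(1+t\lambda)^{-1}dt\leq C_b(1+\lambda)^{b-1}$. By stationarity and \eqref{e.rough},
\[
\E\iint\frac{\mu_n(dt)\,\mu_n(dt')}{|t-t'|^b}\leq C\sum_S\widehat\nu(S)^2(1+|S|)^{-(1-b)/\gamma}\,.
\]
If $b<1-(2-\eps)\gamma$, the right-hand side is finite by \eqref{e.sum}. It also bounds the second moment of the mass of $\mu_n$.

By the Paley--Zygmund and Markov inequalities, there is $C'$ such that, with probability at least $1/C'$, the measure $\mu_n$ has mass at least $1/2$ and $b$-energy at most $C'$. With probability at least $1/C'$ this occurs for infinitely many $n$. A weak limit along such $n$ is a nonzero measure of finite $b$-energy supported on $\bigcap_n\mathcal T_n$. By Frostman's criterion, this set has dimension at least $b$.

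The set of exceptional times is unchanged by automorphisms of $\G$, which gives the almost sure statement. Brownian labels are i.i.d., and the two other dynamics of Definition~\ref{d.ex} are mixing under translations. So the last assertion follows from Proposition~\ref{p.ex}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.two}]
Let $\omega_{t,t'}=\eta_t\wedge\eta'_{t'}$, which has law $\Pro$. Its edges are independent. For $t,t'\leq1$, the correlation of $\omega_{0,0}(e)$ and $\omega_{t,t'}(e)$ lies in $[0,e^{-c(t+t')}]$. The variable $\iint_{[0,1]^2}\varphi_n(\omega_{t,t'})\,dt\,dt'$ therefore has mean $1$ and second moment at most $C\sum_S\widehat\nu(S)^2(1+|S|)^{-2}$. This is finite by \eqref{e.sum}.

Replace the set of open times of each edge, in $\eta$ and in $\eta'$, by its closure. As above, with positive probability there is then a pair $(t,t')$ at which $C_o$ is infinite. Almost surely no two clocks ring at once, so taking closures added at most two open edges at $(t,t')$. Removing them leaves an infinite cluster. By ergodicity the probability is $1$.
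\end{proof}

\section{Low frequencies of the incipient infinite cluster}\label{s.spec}

We now prove Theorem~\ref{t.spec}. All constants depend only on $p$.

\subsection{Capacities}

A \textbf{state} is a triple $(W,A,D)$. Here $W$ is a finite set of vertices, called visited, and $A,D$ are disjoint sets of edges from $W$ to $V\setminus W$. For such an edge $e$, let $e^+$ be its endpoint outside $W$. Let $H_W$ be the set of vertices joined to a green vertex by an open path that avoids $W$.

We say that $e$ \textbf{touches} if $e^+\in H_W$, and that $e$ \textbf{succeeds} if it touches and is open. A set of edges touches, or succeeds, if one of its elements does. A set that does not succeed \textbf{fails}. The \textbf{capacity} of the state is
\[
Z(W,A,D)=\Lim[A\text{ succeeds or }D\text{ touches}]\,.
\]
So the edges of $D$ are counted as open. We omit $D$ from the notation when it is empty. The capacity is a deterministic function of the state. It is nondecreasing and subadditive in $A$ and $D$. It does not increase if we enlarge $W$ and delete the edges of $A\cup D$ that end at the new vertices.

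We use two operations.
\begin{itemize}
\item To \textbf{absorb} $e\in A\cup D$, add $x=e^+$ to $W$ and delete from $A$ and $D$ all edges ending at $x$. Then add to $A$ all edges from $x$ to unvisited vertices.
\item To \textbf{query} $e\in A$, reveal $\omega_e$. Absorb $e$ if it is open, and delete it from $A$ if it is closed.
\end{itemize}
The \textbf{plain exploration} repeatedly queries the first edge of $A$, in a fixed enumeration of $E$. Since clusters are finite, it almost surely ends with $A=\emptyset$.

\begin{lem}\label{l.cap}
Absorbing an edge of $D$ does not change the capacity. For $e\in A$, let
\[
X=\Lim\big[e\text{ touches},\ A\setminus\{e\}\text{ fails},\ D\text{ does not touch}\big]\,.
\]
Then $0\leq X\leq1$. Querying $e$ changes the capacity by $(\omega_e-p)X$. Deleting $e$ changes it by $-pX$, and moving $e$ to $D$ changes it by $(1-p)X$.

Moreover, the quantity
\[
\Pi(W,A,D)=\Lim[A\text{ fails and at least two edges of }D\text{ touch}]
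\]
is unchanged in expectation when $e$ is queried.
\end{lem}

\begin{proof}
Consider the absorption of an edge ending at $x$. By \eqref{e.L} we may ignore the event that $x$ is green. Off this event we have two facts:
\begin{itemize}
\item $x\in H_W$ if and only if one of the edges newly added to $A$ succeeds in the new state;
\item if $x\notin H_W$, then $H_{W\cup\{x\}}=H_W$, and the deleted edges did not touch.
\end{itemize}
So the event defining $Z$ in the new state is the event defining $Z$ in the old state, with the absorbed edge counted as open. For an edge of $A$, the same is true of the event defining $\Pi$.

This proves the first claim. It also shows that absorbing $e\in A$ gives the same capacity as moving it to $D$. That capacity exceeds by $X$ the one obtained by deleting $e$. Since $\omega_e$ is independent of $H_W$ and of the other edges, the old value of $Z$ is the average of these two values, with weights $p$ and $1-p$. Likewise, the old value of $\Pi$ is the average of its values after absorbing and after deleting $e$. Finally, $X\leq1$ by \eqref{e.L}.
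\end{proof}

The next lemma is the Schramm--Steif inequality \cite[Theorem 1.8]{SS} in our setting. We include the short proof, which is theirs. Write $g^{(j)}=\sum_{|S|=j}\widehat g(S)\chi_S$.

\begin{lem}\label{l.SS}
Let $(W,A)$ have capacity $Z$. Let $E^*$ consist of $A$ and of the edges with no endpoint in $W$. For every local function $g$ of the edges in $E^*$,
\[
\Lim\big[g\,\un_{A\text{ succeeds}}\big]\leq Z\,\E[g]+\sum_{j\geq1}\sqrt{2jZ}\,\|g^{(j)}\|_2\,.
\]
\end{lem}

\begin{proof}
Fix $q$ and a large ball. Find the green vertices of the ball outside $W$, explore their clusters in $\G\setminus W$, and reveal all edges of $E^*$ incident to these clusters. Let $\mathcal R$ be the set of revealed edges and $\mathcal G$ the information obtained. Then $\Pro_q[e\in\mathcal R]\leq2M(q)$ for every $e$. Let $Y\in\mathcal G$ be the event that an open edge of $A$ ends in one of these clusters. As the ball grows, $Y$ increases to $\{A\text{ succeeds}\}$.

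Let $h=g^{(j)}$ with $j\geq1$. Given $\mathcal G$, the function $h$ of the remaining edges has constant term $\E_q[h\mid\mathcal G]$. It keeps the coefficient $\widehat h(S)$ for each $S$ of size $j$ disjoint from $\mathcal R$. By Parseval's identity,
\[
\E_q[h^2\mid\mathcal G]\geq\E_q[h\mid\mathcal G]^2+\sum_{S\cap\mathcal R=\emptyset}\widehat h(S)^2\,.
\]
Taking expectations, we get
\[
\E_q\big[\E_q[h\mid\mathcal G]^2\big]\leq\sum_S\widehat h(S)^2\,\Pro_q[S\cap\mathcal R\neq\emptyset]\leq2jM(q)\|h\|_2^2\,.
\]
Hence $\E_q[h\un_Y]\leq(2jM(q)\Pro_q[Y])^{1/2}\|h\|_2$. Sum over $j$, let the ball grow, divide by $M(q)$ and take the limit.
\end{proof}

\subsection{Finding a switch at one scale}

During an exploration, we call the current state \textbf{clean} if two conditions hold. First, the edges of $A\cup D$ and the edges with no endpoint in $W$ are unrevealed. Second, all other edges leaving $W$ have been revealed and are closed.

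\begin{prop}\label{p.stage}
There are $L\geq1$ and $c_0\in(0,1)$ with the following property. Let $y\geq4$, and let $(W_0,A_0)$ be a clean state of capacity $Z_0\in[y,y+1]$. Let $(U_e)_{e\in E}$ be independent uniform variables on $[0,1]$.

There is a procedure which uses $U$, reveals edges one at a time, and almost surely ends in a state $(W',A')$ of capacity $Z'$. It may designate one edge as a \textbf{switch}; let $I$ be the indicator that it does. It satisfies:
\begin{enumerate}
\item[(i)] The visited set only grows, and no edge with both endpoints in $W_0$ is revealed. All states met are clean and have capacity at most $3Ly$.
\item[(ii)] A switch $e$ is unrevealed and satisfies $U_e\leq1/y$. Its endpoints are both in $W'$, but not both in $W_0$. Every open path from $W_0$ to $V\setminus W'$ uses $e$.
\item[(iii)] $\E\big[Z'\,p^{3I/2}\big]\leq(1-c_0)Z_0$.
\end{enumerate}
\end{prop}

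\paragraph{A. The procedure.}
We will choose constants $R\geq2$, then $L\geq2R$, then $a\in(0,1/2]$. For the current state, write
\[
Z=Z(W,A)\,,\qquad Z^+=Z(W,A,D)\,.
\]
For the first edge $e$ of $A$, let $X$ and $X^+$ be the quantities of Lemma~\ref{l.cap} in the states $(W,A)$ and $(W,A,D)$. Then $X^+\leq X$, and
\begin{equation}\label{e.diff}
X-X^+=\Lim\big[e\text{ touches},\ A\setminus\{e\}\text{ fails},\ D\text{ touches}\big]\,.
\end{equation}
We start from $(W_0,A_0,\emptyset)$.

\medskip\noindent\textbf{Step 1.} Let $e$ be the first edge of $A$, and let $\theta=aX/y$. If $U_e\leq\theta$, \textbf{set $e$ aside}, that is, move it to $D$ without revealing it. Otherwise query it. Repeat until $Z^+\geq2y$ or $A=\emptyset$.

\medskip\noindent\textbf{Step 2.} Run the plain exploration until $Z^+\geq Ry$ or $A=\emptyset$. Call $\tau$ the time at which this step ends. If $A_\tau\neq\emptyset$, put the edges of $D$ back into $A$ and stop.

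\medskip\noindent\textbf{Step 3.} Now $A_\tau=\emptyset$. Absorb the first edge $e$ of $D$, and run the plain exploration until $A=\emptyset$ or $Z(W,A)\geq Ly$. In the first case, repeat with the first edge still in $D$; stop if there is none. In the second case, call $e$ the \textbf{candidate}. Let $C$ be the set of vertices visited starting from $e^+$, and go to Step 4.

\medskip\noindent\textbf{Step 4.} Absorb all remaining edges of $D$. Let $B$ denote the current set of edges of $A$ with no endpoint in $C$. Query edges of $B$ only, until $B=\emptyset$ or $Z(W,B)\geq Ly$. In the second case, stop. In the first case, reveal all edges between $C$ and the vertices visited in Step 4, and stop. The candidate $e$ is then a switch if these edges are all closed and no other edge of $D_\tau$ ends in $C$.

\medskip

Each step ends almost surely, because clusters are finite. Queries and moves to $D$ change capacities by at most $1$. In particular,
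\[
\kappa:=Z^+_\tau\leq Ry+1\leq Ly\,.
\]
By monotonicity and subadditivity, the capacity is at most $Ly+1+\kappa$ in Step 3. By Lemma~\ref{l.cap} and monotonicity, $Z(W,B)\leq\kappa$ just after the absorptions in Step 4. The edges leaving $C$ have capacity at most $Ly+1$ throughout that step, so the total capacity is at most $2(Ly+1)$. This proves (i).

For (ii), suppose that $e$ is a switch, and consider the set $W'\setminus C\supseteq W_0$. The edges leaving $W_\tau$ are closed or in $D_\tau$. Every edge of $D_\tau$ other than $e$ ends in $W'\setminus C$. The other vertices of $W'\setminus C$ were visited in Steps 3 and 4, and all their edges to $C$ or to $V\setminus W'$ are closed. So $e$ is the only edge leaving $W'\setminus C$ that can be open. The remaining claims in (ii) are clear.

\paragraph{B. The edges set aside.}
Let
\[
u=\E[\kappa\,;A_\tau=\emptyset]\,.
\]
The next lemma says that $u$ has at least order $a$, while pairs of edges set aside contribute only at order $a^2$.

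\begin{lem}\label{l.aside}
If $R$ is large enough, then for all $a\leq1/2$ and $y\geq4$,
\[
u\geq\frac{pay}{32}\qquad\text{and}\qquad\E[\Pi_\tau]\leq C_2\,a^2y\,,
\]
where $R$ and $C_2$ depend only on $p$.
\end{lem}

\begin{proof}
All the processes below are bounded up to time $\tau$, so optional stopping applies. A query changes $(Z,Z^+)$ by $(\omega_e-p)(X,X^+)$. Setting an edge aside changes it by $(-pX,(1-p)X^+)$. Let
\[
Q=\E\sum_{\text{Step 1}}X^2\,.
\]
We first check that
\begin{equation}\label{e.Q}
y^2/16\leq Q\leq C_1y^2\,,\qquad\text{where }C_1=\frac9{p^2(1-p)}\,.
\end{equation}
In Step 1, the process $2y+1-Z$ is a submartingale with values in $[0,3y]$. Its increments have conditional second moment at least $p^2(1-p)X^2$. This gives the upper bound.

For the lower bound, write each of $Z-Z_0$ and $Z^+-Z_0$ as a martingale plus a drift. At the end of Step 1, each martingale has variance at most $Q$. The absolute values of the two drifts have total expectation at most $aQ/y$. At that time, one of the two processes has absolute value at least $y-1$. Hence $y-1\leq2\sqrt Q+aQ/y$, which forces $Q\geq y^2/16$.

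Now consider
\[
\Psi=(Z^+)^2-Z^2\geq0\,,
\]
which starts at $0$. A query changes it by $-p(1-p)\big(X^2-(X^+)^2\big)$ on average. Setting an edge aside increases it by at most $2Z^+X+X^2\leq5yX$. The latter happens only in Step 1, with probability $\theta=aX/y\leq1/2$. Since $X^2-(X^+)^2\geq X(X-X^+)$, we obtain
\begin{equation}\label{e.key}
\E[\Psi_\tau]+\frac{p(1-p)}2\,\E\sum_{\text{Steps 1, 2}}X(X-X^+)\leq5aQ\leq5C_1ay^2\,.
\end{equation}
Both claims follow from this inequality.

The difference $\Delta=Z^+-Z$ is unchanged on average by a query. It increases by at least $pX$ when an edge is set aside. Thus $\E[\Delta_\tau]\geq paQ/y\geq pay/16$. If $A_\tau\neq\emptyset$, then $Z^+_\tau\geq Ry$, and so $\Delta_\tau\leq\Psi_\tau/(Ry)$. If $A_\tau=\emptyset$, then $\Delta_\tau=\kappa$. By \eqref{e.key},
\[
u\geq\frac{pay}{16}-\frac{5C_1ay}R\,.
\]
We take $R=160\,C_1/p$.

Next, $\Pi$ starts at $0$ and is unchanged on average by a query. Suppose that $e$ is set aside. If the event defining $\Pi$ holds afterwards but not before, then $e$ touches, $A\setminus\{e\}$ fails and $D$ touches. By \eqref{e.diff}, $\Pi$ therefore increases by at most $X-X^+$. Using \eqref{e.key} again,
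\[
\E[\Pi_\tau]\leq\frac ay\,\E\sum_{\text{Step 1}}X(X-X^+)\leq\frac{10\,C_1}{p(1-p)}\,a^2y\,.\qedhere
\]
\end{proof}

\paragraph{C. End of the proof of Proposition~\ref{p.stage}.}
It remains to prove (iii). During Steps 3 and 4, the capacity $Z(W,A,D)$ is a bounded martingale started from $\kappa$. Hence $\E[Z'\,;A_\tau=\emptyset]=u$. We now bound
\[
v=\E[Z'\,;A_\tau=\emptyset,\ I=0]\,.
\]
Condition on the history up to time $\tau$. If there is no candidate, then $Z'=0$. Otherwise there are two ways to end without a switch.

\emph{First, $Z(W,B)$ may reach $Ly$.} A candidate is found with probability at most $\kappa/(Ly)$, since this requires the capacity to reach $Ly$. In Step 4, $Z(W,B)$ is a nonnegative martingale started from a value at most $\kappa$. So it reaches $Ly$ with conditional probability at most $\kappa/(Ly)$. Since $Z'\leq2(Ly+1)$ and $\kappa\leq2Ry$, this case contributes at most
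\[
2(Ly+1)\Big(\frac\kappa{Ly}\Big)^2\leq\frac{8R}L\,\kappa\,.
\]

\emph{Second, $B$ may become empty without $e$ being a switch.} Then there is an edge $e'\neq e$ of $D_\tau$ whose outer endpoint is in $C$, or is joined to $C$ by revealed open edges outside $W_\tau$. All edges of $A'$ start in $C$. So if $A'$ succeeds, then both $e$ and $e'$ touch in the state at time $\tau$.

Let $T$ be one possible outcome of Steps 3 and 4 of this kind. It is an event depending on finitely many edges, and it is independent of $\{A'\text{ succeeds}\}$. Its contribution is therefore
\[
\Pro[T]\,Z'=\Lim\big[T\cap\{A'\text{ succeeds}\}\big]\,.
\]
The outcomes $T$ are disjoint. By positivity of $\Lim$, any finite sum of these contributions is at most $\Pi_\tau$. Hence so is the full sum.

Taking expectations and using Lemma~\ref{l.aside},
\[
v\leq\frac{8R}L\,u+C_2a^2y\leq\Big(\frac{8R}L+\frac{32\,C_2a}p\Big)u\,.
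\]
We choose $L$ large and $a$ small so that $v\leq(p-p^{3/2})u/2$.

Finally, let $Z^*=Z(W,A\cup D)$. Setting an edge aside does not change $Z^*$, so it is a martingale during Steps 1 and 2. If $A_\tau\neq\emptyset$, then $Z'=Z^*_\tau$ and $I=0$. If $A_\tau=\emptyset$, then $Z^*_\tau\geq p\kappa$, because a set of edges that touches succeeds with conditional probability at least $p$. Therefore
\[
\E\big[Z'p^{3I/2}\big]\leq(Z_0-pu)+p^{3/2}u+v\leq Z_0-\tfrac12(p-p^{3/2})u\,.
\]
Since $u\geq pay/32\geq paZ_0/64$, this proves (iii). \qed

\subsection{The proof of Theorem~\ref{t.spec}}

It is enough to treat large $k$. Fix $n$, and let
\[
g=\sum_{S\subseteq E_n}e^{-2|S|/k}\,\widehat\nu(S)\chi_S\,,\qquad m=\nu(g)=\sum_{S\subseteq E_n}e^{-2|S|/k}\,\widehat\nu(S)^2\,.
\]
We will show that $m\leq Ck^{2-\eps}$, uniformly in $n$. The theorem follows by letting $n\to\infty$.

The function $g$ is nonnegative, since it is obtained by averaging $\varphi_n$ over an independent resampling of each edge with probability $1-e^{-2/k}$. Moreover,
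\begin{equation}\label{e.g}
\E[g^2]\leq\sum_Se^{2|S|/k}\,\widehat g(S)^2=m\,,\qquad\sum_S|S|\,\widehat g(S)^2\leq km\,.
\end{equation}

\paragraph{A. The exploration.}
Let $y_j=(3L)^jk^{3/2}$ and $J=\lfloor c_1\log k\rfloor$. Choose $c_1>0$ small enough that
\begin{equation}\label{e.J}
y_J\leq k^2\qquad\text{and}\qquad p^J\geq k^{-1/2}\,.
\end{equation}
Start with $W=\{o\}$, and with $A$ the set of edges at $o$. This state has capacity $1$. For $j=0,\dots,J-1$, run the plain exploration until the capacity is at least $y_j$. Then apply Proposition~\ref{p.stage} with $y=y_j$ and new uniform variables. After the last stage, run the plain exploration until the capacity is at least $k^2$. We stop earlier if $A$ and $D$ both become empty.

From now on $(W,A)$ is the final state and $Z$ is its capacity. Let $\cS=\{A\neq\emptyset\}$. On $\cS$ we have $k^2\leq Z\leq k^2+1$, and off $\cS$ we have $Z=0$. Let $\Sigma$ be the set of switches, so that $|\Sigma|\leq J$. The switches are never revealed. The capacity is a martingale during the plain explorations, so Proposition~\ref{p.stage}(iii) gives
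\begin{equation}\label{e.gain}
\E\big[\un_{\cS}\,p^{3|\Sigma|/2}\big]\leq k^{-2}\,\E\big[Z\,p^{3|\Sigma|/2}\big]\leq k^{-2}(1-c_0)^J\,.
\end{equation}

The \textbf{transcript} of the exploration is the list of its successive actions, together with the states of the revealed edges. Let $O$ be the event that all switches are open. An open path from $o$ to a green vertex outside $W$ uses every switch, and it leaves $W$ for the last time through an edge of $A$. Hence
\begin{equation}\label{e.incl}
\{o\leftrightarrow\green\}\subseteq\{W\text{ contains a green vertex}\}\cup\big(O\cap\{A\text{ succeeds}\}\big)\,.
\end{equation}

We also run the exploration with $\omega\sim\nu$, keeping the uniform variables independent of $\omega$. Let us check that it still ends. All states met are clean. So the probability of a partial transcript under $\nu$ is at most its probability under $\Pro$ times the current capacity, which is at most $k^2+1$. There are finitely many partial transcripts of each length. Thus the probability under $\nu$ of making more than $i$ actions is at most $k^2+1$ times the same probability under $\Pro$. It tends to $0$ as $i\to\infty$.

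\paragraph{B. Far from the origin.}
Let $E^*$ be as in Lemma~\ref{l.SS}, for the final state. Let $\cF$ be generated by the transcript and by the edges outside $E^*$. Then $O\in\cF$. Given $\cF$, the edges of $E^*$ are independent with parameter $p$. Let $g_\cF$ be $g$, viewed as a function of these edges, and set
\[
\Gamma_1=\sum_{j\geq0}\|g_\cF^{(j)}\|_2^2=\E[g^2\mid\cF]\,,\qquad\Gamma_2=\sum_{j\geq0}e^{2j/k}\|g_\cF^{(j)}\|_2^2\,.
\]

We claim that $\E[\Gamma_2]\leq m$. To see this, let $\|f\|_*^2=\sum_Se^{2|S|/k}\widehat f(S)^2$. Write $f=f_0+\chi_{\{e\}}f_1$, where $f_0$ and $f_1$ do not depend on $\omega_e$. After $\omega_e$ is revealed, the expected squared norm is
\[
\|f_0\|_*^2+\|f_1\|_*^2\leq\|f_0\|_*^2+e^{2/k}\|f_1\|_*^2=\|f\|_*^2\,.
\]
So the squared norm of the restriction of $g$ is a supermartingale along any sequence of revealed edges. By \eqref{e.g} it starts from $m$, which proves the claim.

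We have $\sum_{j\geq1}je^{-j/k}\leq k^2$. Applying the Cauchy--Schwarz inequality twice,
\[
\sum_{j\geq1}\sqrt j\,\|g_\cF^{(j)}\|_2\leq k\Big(\sum_{j\geq1}e^{j/k}\|g_\cF^{(j)}\|_2^2\Big)^{1/2}\leq k\,\Gamma_1^{1/4}\Gamma_2^{1/4}\,.
\]
Also $\E[g\mid\cF]\leq\Gamma_1^{1/2}\leq\Gamma_1^{1/4}\Gamma_2^{1/4}$. Since $Z\leq k^2+1$, Lemma~\ref{l.SS} gives
\[
\Lim\big[g_\cF\,\un_{A\text{ succeeds}}\big]\leq4k^2\,\Gamma_1^{1/4}\Gamma_2^{1/4}\,.
\]

Now decompose $\nu(g)$ over the countably many complete transcripts. For each of them, use $g\geq0$, \eqref{e.incl} and \eqref{e.L}. We obtain
\[
m\leq4k^2\,\E\big[\un_{\cS\cap O}\,\Gamma_1^{1/4}\Gamma_2^{1/4}\big]\,.
\]
Let $\cS_\ell=\cS\cap\{|\Sigma|=\ell\}$. Then $\Pro[\cS_\ell\cap O]=p^\ell\,\Pro[\cS_\ell]$. By H\"older's inequality,
\begin{equation}\label{e.far}
m\leq4k^2\,m^{1/4}\sum_{\ell=0}^J\big(p^\ell\,\Pro[\cS_\ell]\big)^{1/2}\,\E\big[\un_{\cS_\ell\cap O}\,g^2\big]^{1/4}\,.
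\end{equation}

\paragraph{C. Near the origin.}
Let $\cH$ be generated by the uniform variables, the transcript, and the edges outside $\Sigma$. Given $\cH$, the switches are independent with parameter $p$. Let $\bar g=\E[g\mid\cH]$, and let $\partial_eg$ be the difference between the values of $g$ with $e$ open and with $e$ closed.

An edge $e$ can be a switch only if, for some $j$, its uniform variable at stage $j$ is at most $1/y_j$. This event is independent of $\omega$ and has probability at most $2k^{-3/2}$. By the Efron--Stein inequality given $\cH$, and then by \eqref{e.g},
\[
\E\big[(g-\bar g)^2\big]\leq p(1-p)\,\E\sum_{e\in\Sigma}(\partial_eg)^2\leq2k^{-3/2}\sum_S|S|\,\widehat g(S)^2\leq2k^{-1/2}m\,.
\]
On the other hand, $\Pro[O\mid\cH]=p^\ell$ on $\cS_\ell$, and $\E[\bar g^2]\leq m$. Using \eqref{e.J}, we get for every $\ell\leq J$
\[
\E\big[\un_{\cS_\ell\cap O}\,g^2\big]\leq2p^\ell m+4k^{-1/2}m\leq6p^\ell m\,.
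\]

Insert this in \eqref{e.far}, and use the Cauchy--Schwarz inequality and \eqref{e.gain}:
\[
m\leq Ck^2\sqrt m\,\sum_{\ell=0}^J\big(p^{3\ell/2}\,\Pro[\cS_\ell]\big)^{1/2}\leq Ck\sqrt m\,\big((J+1)(1-c_0)^J\big)^{1/2}\,.
\]
Since $m$ is finite, it follows that $m\leq C^2k^2(J+1)(1-c_0)^J$. As $J=\lfloor c_1\log k\rfloor$, this is $O(k^{2-\eps})$ for any $\eps<c_1\log\frac1{1-c_0}$. This proves Theorem~\ref{t.spec}. \qed

\section{Open questions}

\begin{enumerate}
\item \textbf{The optimal exponent.} Is $\sum_{|S|\leq k}\widehat\nu(S)^2=O(k)$ on every quasi-transitive graph? This would give exceptional times for all $\gamma<1$, and dimension at least $1/2$ for the dynamics of Definition~\ref{d.ex}. It would be the best general bound. Indeed, with an exponent below $1$ the argument of Section~\ref{s.times} would apply to Poisson clocks, which have no exceptional time in high dimensions.

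\item \textbf{Poisson clocks and exclusion in dimension three.} We expect exceptional times on $\Z^d$ for $3\leq d\leq5$. By the argument of \cite{HPS}, their existence would imply that the percolation probability does not grow linearly above $p_c$. A proof must therefore use that the dimension is low, which ours never does.

\item \textbf{The continuum.} Does the critical Boolean model of \cite{BMW} in $\R^3$, with Brownian particles, have exceptional times? Our third example reads the particles through a lattice, and the comparison in Section~\ref{s.ex} depends on this.
\end{enumerate}

\end{document}
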